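\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\M{\mathbb{M}}
\newcommand\D{\mathcal{D}}
\newcommand\vol{\operatorname{vol}}

\begin{document}

\title[Gowers uniformity without nilsequences]{Gowers uniformity of the M\"obius and von Mangoldt functions without nilsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Tao and Ter\"av\"ainen on the $U^k[N]$ norms of the M\"obius and von Mangoldt functions, with effective constants and with $(\log\log N)^{-c}$ replaced by $(\log N)^{-c}$. The proof uses no inverse theorem for the Gowers norms, no nilsequences and no transference principle. Vaughan's identity, the Cauchy--Schwarz inequality and Parseval's identity suffice to lower the degree of the norm one step at a time, with polynomial losses, until only sums over arithmetic progressions remain.
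\end{abstract}

\maketitle

\section{Introduction}

Let $k\geq 2$ be a fixed integer, let $N$ be a real number that is large in terms of $k$, and put
\[
L\coloneqq\log N,\qquad Q\coloneqq\exp(L^{1/10}).
\]
The letters $c$ and $C$ stand for small and large positive constants, which may change at each occurrence. They and all implied constants are effective and depend only on $k$.

Our subject is the size of the M\"obius function $\mu$ and the von Mangoldt function $\Lambda$ on $[N]\coloneqq\Z\cap[1,N]$ in the following norms.

\begin{definition}[Uniformity norms]
Let $f\colon\Z\to\C$ and $s\geq1$. For $h\in\Z^s$ put
\[
\Delta_hf(n)\coloneqq\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}f(n+\omega\cdot h),
\]
where $\mathcal C$ is complex conjugation and $|\omega|=\omega_1+\dots+\omega_s$. The unnormalized Gowers norm (for $f$ of finite support) and the Gowers norm on $[N]$ are given by
\[
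\|f\|_{\tilde U^s}^{2^s}\coloneqq\sum_{n\in\Z}\sum_{h\in\Z^s}\Delta_hf(n),
\qquad
\|f\|_{U^s[N]}\coloneqq\frac{\|f1_{[N]}\|_{\tilde U^s}}{\|1_{[N]}\|_{\tilde U^s}}.
\]
With $J$ ranging over the arithmetic progressions in $[N]$, we also put
\[
\|f\|_{U^{1+}[N]}\coloneqq\frac1N\max_J\Big|\sum_{n\in J}f(n)\Big|.
\]
\end{definition}

The primes are biased to small moduli, so $\Lambda$ has to be compared with the \emph{Cram\'er model}
\[
\Lambda_w(n)\coloneqq\frac{P(w)}{\varphi(P(w))}1_{(n,P(w))=1},\qquad P(w)\coloneqq\prod_{p<w}p.
\]

Qualitative uniformity of $\mu$ and $\Lambda-\Lambda_w$ for every $k$ comes from the work of Green, Tao and Ziegler \cite{gt-linear,gt-mobius,gtz}. Tao and Ter\"av\"ainen \cite[Theorem 1.4]{tt} proved the effective bounds
\begin{equation}\label{tt-bound}
\|\mu\|_{U^k[N]}\ll(\log\log N)^{-c},\qquad
\|\Lambda-\Lambda_w\|_{U^k[N]}\ll(\log\log N)^{-c}+w^{-c}
\end{equation}
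for $2\leq w\leq Q$. They used the inverse theorem of Manners \cite{manners}, the equidistribution theory of \cite{gt-nil} with the dependence on dimension made explicit, and a transference principle. Leng \cite{leng} removed the transference principle, and saved a factor $\exp(-L^c)$ for $\Lambda$ after correcting for a Siegel zero. His proof combines a sharper equidistribution theorem with the quasipolynomial inverse theorem of Leng, Sah and Sawhney \cite{lss}. The recent results for short intervals \cite{mpptw,teravainen} also pass through an inverse theorem and nilsequences, as does every proof for general $k$ of which we are aware.

We show that none of this machinery is needed.

\begin{theorem}[Logarithmic uniformity of M\"obius and von Mangoldt]\label{main}
We have
\begin{equation}\label{main-mu}
\|\mu\|_{U^k[N]}\ll(\log N)^{-c}
\end{equation}
and, for all $2\leq w\leq Q$,
\begin{equation}\label{main-lambda}
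\|\Lambda-\Lambda_w\|_{U^k[N]}\ll(\log N)^{-c}+w^{-c}.
\end{equation}
\end{theorem}

This contains \eqref{tt-bound}. The bound \eqref{main-lambda} can also be obtained by combining \cite{leng} with \cite{tt}, so our main contribution is the proof. Apart from elementary estimates and the basic properties of the Gowers norms, it quotes only the classical theory of primes in arithmetic progressions (Theorem~\ref{classical}).

\subsection{Polynomial dependence}

Without an inverse theorem the losses are merely polynomial, and we also obtain the following estimate, which appears to be new for $k\geq3$.

\begin{theorem}[Progressions control the Gowers norms of M\"obius]\label{mu-poly}
We have
\[
\|\mu\|_{U^k[N]}\ll L^C\|\mu\|_{U^{1+}[N]}^c.
\]
\end{theorem}

A qualitative statement of this kind, for all bounded multiplicative functions, was proved by Frantzikinakis and Host \cite{fh} by means of the inverse theorem.

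\begin{remark}
By Theorem~\ref{mu-poly}, a power saving for $\mu$ in progressions implies $\|\mu\|_{U^k[N]}\ll N^{-c}$, a bound of the type suggested in \cite[Remark 2.9]{tt}. Such a saving is a standard consequence of the generalized Riemann hypothesis, or of any zero-free half-plane $\operatorname{Re}s>\sigma_0$, $\sigma_0<1$, common to all Dirichlet $L$-functions. A half-plane of this kind is the main result of the recent preprint \cite{openai}. Nothing below depends on that preprint.
\end{remark}

\section{Discussion and plan of the proof}

The heart of the paper is a general form of Theorem~\ref{mu-poly}, which applies to the following class of functions.

\begin{definition}[Admissible functions]\label{admissible}
Let $1\leq M\leq N$ and $f\colon[N]\to\R$.
\begin{itemize}
\item[(i)] We call $f$ a \emph{Type I sum of length $M$} if $f=v\cdot(\lambda*\chi)$, where $v\colon[N]\to[0,1]$ is monotone, $\chi$ is a real Dirichlet character to some modulus $q\geq1$, and $\lambda$ is a real sequence supported on $[N/(qM)]$ and bounded in absolute value by the divisor function $\tau$.
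\item[(ii)] We call $f$ \emph{$M$-negligible} if $\sum_{n\leq N}|f(n)|\leq N/M$.
\item[(iii)] We call $f$ \emph{$M$-admissible} if it is a linear combination of $\mu$, $\Lambda$, Type I sums of length $M$ and $M$-negligible functions, with coefficients whose absolute values sum to at most $1$.
\end{itemize}
\end{definition}

\begin{theorem}[Degree lowering]\label{lowering}
If $g\colon[N]\to[-1,1]$ is $M$-admissible, then
\[
\|g\|_{U^k[N]}\ll L^C\big(\|g\|_{U^{1+}[N]}+M^{-1}\big)^c.
\]
\end{theorem}

Theorem~\ref{mu-poly} is the case $g=\mu$, $M=N$, since $\|\mu\|_{U^{1+}[N]}\geq1/N$. To overcome the factor $L^C$ with effective constants, we follow \cite{tt} and build a possible Siegel zero into the model for $\Lambda$. We need the following classical facts.

\begin{theorem}[Primes in progressions]\label{classical}
Let $c_0>0$ be a sufficiently small absolute constant. There is at most one pair $(\chi,\beta)$ in which $\chi$ is a primitive character of conductor $q<Q$ and $\beta>1-c_0/\log Q$ is a real zero of its $L$-function. If this exceptional pair exists, then $\chi$ is quadratic and $1-\beta\gg q^{-1/2}(\log q)^{-2}$, so that
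\begin{equation}\label{q-large}
q\gg L^{1/10}.
\end{equation}
For $1\leq d<Q$, $(b,d)=1$ and $0\leq x\leq N$ we have
\begin{equation}\label{pnt}
\sum_{\substack{n\leq x\\ n\equiv b\ (d)}}\Lambda(n)
=\frac1{\varphi(d)}\Big(x-1_{q\mid d}\,\chi(b)\frac{x^\beta}{\beta}\Big)+O(N/Q),
\end{equation}
where the term containing $\chi$ is omitted if there is no exceptional pair.
\end{theorem}

These are \cite[Corollaries 11.10, 11.12 and 11.17]{mv}. The last has the error term $O(Ne^{-c\sqrt L})$. It may also contain a term from a real zero other than $\beta$, but such a term is $O(N\exp(-c_0L^{9/10}))$. Both are $O(N/Q)$.

\begin{definition}[Siegel model, after \cite{tt}]
Put $\tilde\Lambda(n)\coloneqq\Lambda_Q(n)(1-\chi(n)n^{\beta-1})$ if the exceptional pair exists, and $\tilde\Lambda\coloneqq\Lambda_Q$ if it does not.
\end{definition}

\begin{proposition}[Properties of the models]\label{models}\
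\begin{itemize}
\item[(i)] $\|\Lambda_Q-\Lambda_w\|_{U^k[N]}\ll w^{-c}$ for $2\leq w\leq Q$.
\item[(ii)] $\|\tilde\Lambda-\Lambda_Q\|_{U^k[N]}\ll L^{-c}$.
\item[(iii)] On $[N]$, the function $(\Lambda-\tilde\Lambda)/L$ takes values in $[-1,1]$ and is $Q$-admissible.
\item[(iv)] $\|\Lambda-\tilde\Lambda\|_{U^{1+}[N]}\ll L/Q$.
\end{itemize}
\end{proposition}

These statements have counterparts in \cite{tt}, and we prove them afresh in Section~\ref{sec:sieve}. Parts (iii) and (iv), together with Theorem~\ref{lowering}, give
\begin{equation}\label{siegel-bound}
\|\Lambda-\tilde\Lambda\|_{U^k[N]}\ll Q^{-c},
\end{equation}
and then (i), (ii) and the triangle inequality give \eqref{main-lambda}. In Section~\ref{sec:mobius} we deduce \eqref{main-mu} from \eqref{main-lambda}, so no Siegel model for $\mu$ is required.

Here is an informal account of Theorem~\ref{lowering}. If $g$ has large $U^{s+1}$ norm, it correlates with its dual function $F$. From Vaughan's identity one expects a large Type II sum
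\[
\sum_{A<a\leq2A}\Big|\sum_b\gamma(b)F(ab)\Big|.
\]
This means that for many $h\in\Z^{s-1}$ there is a frequency $\theta$ such that, for many $a$, the function $\Delta_{ah}g(x)$ oscillates like $e^{2\pi i\theta x/a}$ on residue classes modulo $a$. The frequency comes from $\Delta_h\gamma$, so it does not depend on $a$. Now \emph{fix $h$ and let $a$ vary}. The function $\Delta_{ah}g(x)$ is a product of $m=2^{s-1}$ functions of linear forms in $(a,x)$, and $m$ applications of Cauchy--Schwarz remove them all. What remains is an $m$-th difference of $a\mapsto\theta/a$. The $m$-th differences of $1/a$ are nonzero rationals of height $A^{O(1)}$, and this forces $\theta$ onto a major arc. There are few major arcs, so many of the derivatives share one frequency, and hence $g$ has large $U^s$ norm.

This argument loses a power of $A$, so $A$ must be small. We arrange that by taking very unequal parameters in Vaughan's identity. The price is that the Type I sums have a short smooth variable. We turn these into Type II sums as well, by extracting a small prime factor from that variable. The details occupy Sections~\ref{sec:minor} and~\ref{sec:dual}, which do not depend on Section~\ref{sec:sieve}.

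\begin{remark}[Sources of the method]
Degree lowering was developed by Peluse \cite{peluse} and Peluse--Prendiville \cite{pp} for polynomial progressions. Grimmelt and Ter\"av\"ainen \cite{grimmelt} use it to reach the $U^{1+}$ norm for linear patterns with random coefficients. The Cauchy--Schwarz step in Section~\ref{sec:minor} is modelled on Gowers's proof that the frequencies of derivatives respect many additive quadruples \cite{gowers}; compare also the weighted von Neumann inequality in \cite{fhk}. Menon \cite{menon} pairs Type II sums with dual functions, without an inverse theorem, in a problem on sums of digits of primes, where the cancellation comes from the digital weight. The extraction of a prime factor by a Tur\'an--Kubilius estimate is the device of Daboussi and K\'atai \cite{katai}. That a strong enough bound lets one simply divide $\Lambda$ by $\log N$, with no transference, was observed by Leng \cite{leng}.
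\end{remark}

\section{Notation}

We write $X\ll Y$ or $X=O(Y)$ for $|X|\leq CY$, and $X\asymp Y$ for $X\ll Y\ll X$. The notation $a\sim A$ means that $a$ is an integer with $A<a\leq2A$. The letter $p$ is reserved for primes, and $*$ is Dirichlet convolution. Functions on $[N]$ are extended by zero to $\Z$, and \emph{$1$-bounded} means bounded by $1$ in absolute value. We write $\|\theta\|$ for the distance from $\theta$ to $\Z$, and put
\[
e(\theta)\coloneqq e^{2\pi i\theta},\qquad
\hat f(\theta)\coloneqq\sum_nf(n)e(\theta n),\qquad
f_{a,r}(n)\coloneqq f(an+r).
\]
For the empty tuple $h\in\Z^0$ we set $\Delta_hf\coloneqq f$. The Gowers norm at scale $Y$ is
\[
\|f\|_{s,Y}\coloneqq Y^{-(s+1)/2^s}\|f\|_{\tilde U^s},
\]
so that $\|f1_{[Y]}\|_{s,Y}\asymp\|f\|_{U^s[Y]}$ for $Y\geq1$. Here and below $s\leq k$.

A function on $\Z^D$ has \emph{period $m$} if it is invariant under translation by $m\Z^D$. The mean value of a periodic function $\Phi$ is denoted by $\M\Phi$. We use freely the estimates of Chebyshev and Mertens, the bound $\tau(n)\ll_\eta n^\eta$ for fixed $\eta>0$, and the bound $\sum_{n\leq Y}\tau(n)^j\ll_jY(\log2Y)^{2^j-1}$ for fixed $j$.

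\section{Preliminaries on Gowers norms}

For $s\geq2$, the quantity $\|\cdot\|_{\tilde U^s}$ is a norm, and it is unchanged when $f(n)$ is multiplied by $e(\theta n)$. For $s\geq1$ we have the Gowers--Cauchy--Schwarz inequality
\begin{equation}\label{gcs}
\Big|\sum_{n\in\Z}\sum_{h\in\Z^s}\prod_{\omega\in\{0,1\}^s}f_\omega(n+\omega\cdot h)\Big|\leq\prod_\omega\|f_\omega\|_{\tilde U^s};
\end{equation}
see \cite[Appendix B]{gt-linear}. Directly from the definition,
\begin{equation}\label{recursion}
\|f\|_{\tilde U^s}^{2^s}=\sum_{h\in\Z^{s-1}}\Big|\sum_n\Delta_hf(n)\Big|^2,\qquad
\|f\|_{\tilde U^{s+1}}^{2^{s+1}}=\sum_{t\in\Z}\|\Delta_tf\|_{\tilde U^s}^{2^s}.
\end{equation}

The \emph{dual function} of order $s\geq1$ of $g\colon[N]\to[-1,1]$ is
\[
\D_sg(n)\coloneqq N^{-s}\sum_{h\in\Z^s}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}g(n+\omega\cdot h).
\]
It is $1$-bounded, because each $n+h_i$ must lie in $[N]$. It satisfies
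\begin{equation}\label{duality}
\sum_ng(n)\D_sg(n)\asymp N\|g\|_{U^s[N]}^{2^s}
\end{equation}
and, as one sees by separating the last coordinate of $h$,
\begin{equation}\label{dual-rec}
\D_{s+1}g(n)=\frac1N\sum_{|t|<N}g(n+t)\,\D_s(\Delta_tg)(n).
\end{equation}

\begin{lemma}[Dilates of dual functions]\label{dilate}
Let $g\colon[N]\to[-1,1]$, $s\geq1$ and $a\in[2N]$. For every finitely supported $f\colon\Z\to\C$,
\[
\sum_bf(b)\,\D_sg(ab)\ll\frac Na\|f\|_{s,N/a}.
\]
\end{lemma}

\begin{proof}
After splitting $h$ into residue classes modulo $a$, the sum becomes
\[
N^{-s}\sum_{r\in[a]^s}\ \sum_{b\in\Z}\sum_{h\in\Z^s}f(b)\prod_{\omega\neq0}g_{a,\omega\cdot r}(b+\omega\cdot h).
\]
Each $g_{a,\omega\cdot r}$ is $1$-bounded and supported on at most $3N/a$ consecutive integers. By \eqref{gcs}, the sum over $b,h$ is therefore $O((N/a)^{s+1}\|f\|_{s,N/a})$ for each of the $a^s$ values of $r$.
\end{proof}

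\begin{lemma}[Derivatives at a fixed frequency]\label{fixed}
Let $g\colon[N]\to[-1,1]$ and $s\geq2$. For all integers $a\geq1$ and $r$, and all $\theta\in\R$,
\[
\sum_{h\in\Z^{s-1}}\big|\widehat{\Delta_hg_{a,r}}(\theta)\big|^2\leq\|g\|_{\tilde U^s}^{2^s}.
\]
\end{lemma}

\begin{proof}
Expanding the square and using \eqref{recursion}, we find that the left-hand side is
\[
\sum_te(\theta t)\|\Delta_tg_{a,r}\|_{\tilde U^{s-1}}^{2^{s-1}}
\leq\|g_{a,r}\|_{\tilde U^s}^{2^s}=\|g1_{r+a\Z}\|_{\tilde U^s}^{2^s}.
\]
The function $g1_{r+a\Z}$ is the average over $j\in[a]$ of the functions $g(n)e(j(n-r)/a)$, each of which has the same norm as $g$.
\end{proof}

To compute the Gowers norms of periodic functions, we use that $\|f1_{[X]}\|_{\tilde U^s}^{2^s}$ is the sum of $\Delta_hf(n)$ over the integer points of the convex set
\[
\Omega^s_X\coloneqq\{(n,h)\in\R^{s+1}:0<n+\omega\cdot h\leq X\text{ for all }\omega\in\{0,1\}^s\}.
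\]
This set lies in $[-X,X]^{s+1}$ and has volume $\asymp X^{s+1}$. Any two of the forms $n+\omega\cdot h$ are linearly independent modulo every prime, a fact we refer to as \emph{pairwise independence}.

If $D\leq k+1$, $Y\geq1$, the set $\Omega\subset[-Y,Y]^D$ is convex, and $\Phi$ is $1$-bounded with period $m$, then
\begin{equation}\label{lattice}
\sum_{x\in\Omega\cap\Z^D}\Phi(x)=\vol(\Omega)\,\M\Phi+O(mY^{D-1}).
\end{equation}
This is trivial for $m>Y$. Otherwise it follows by tiling $\R^D$ with cubes of side $m$, of which $O((Y/m)^{D-1})$ meet the boundary of $\Omega$.

\begin{lemma}[A Tur\'an--Kubilius inequality for Gowers norms]\label{tk}
Let $\chi$ be a real character modulo $q$, let $A\geq1$, and let $\mathcal P$ be a set of primes $p\sim A$ not dividing $q$. Put $\rho(n)\coloneqq\sum_{p\in\mathcal P}(1_{p\mid n}-1/p)$. Then for $Y\geq1$ and $0<X\leq Y$,
\[
\|\chi\rho1_{[X]}\|_{s,Y}^{2^s}\ll\frac1A+\frac{A^Cq}{Y}.
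\]
\end{lemma}

\begin{proof}
We expand $\Delta_h(\chi\rho)(n)$ as the sum, over the at most $(2A)^{2^s}$ tuples $(p_\omega)_\omega$ of primes in $\mathcal P$, of the functions
\[
\Delta_h\chi(n)\prod_{\omega\in\{0,1\}^s}\Big(1_{p_\omega\mid n+\omega\cdot h}-\frac1{p_\omega}\Big).
\]
Each is $1$-bounded with period at most $q(2A)^{2^s}$. By \eqref{lattice}, it is enough to show that their mean values sum to $O(1/A)$.

By the Chinese remainder theorem, each mean value is the product of a $1$-bounded factor coming from $\chi$ and one factor for each distinct prime in the tuple. A prime that occurs once gives the factor $0$. A prime $p$ that occurs at least twice gives a factor of size at most $(2/p)^2$, by pairwise independence and because $|1_{p\mid n}-1/p|$ has mean at most $2/p$. Grouping the tuples according to which entries coincide, we get a total of
\[
\ll\sum_{j=1}^{2^{s-1}}\Big(\sum_{p\sim A}p^{-2}\Big)^j\ll\frac1A.\qedhere
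\]
\end{proof}

\section{Sieve estimates for the models}\label{sec:sieve}

In this section we prove Proposition~\ref{models}. Brun's pure sieve is enough for this.

\begin{lemma}[Brun's sieve]\label{brun}
Let $D\leq k+1$, let $\Omega\subset[-N,N]^D$ be convex, and let $\Phi\colon\Z^D\to\C$ be $1$-bounded with period at most $Q^2$. For each $p<Q$, let $E_p\subset\Z^D$ have period $p$ and density at most $2^k/p$. Then $\Psi\coloneqq\Phi\prod_{p<Q}(1-1_{E_p})$ satisfies
\[
\sum_{x\in\Omega\cap\Z^D}\Psi(x)=\vol(\Omega)\,\M\Psi+O(N^De^{-\sqrt L}).
\]
\end{lemma}

\begin{proof}
Let $K\coloneqq\lceil\sqrt L\rceil$. For a set $T$ of primes less than $Q$, write $E_T\coloneqq\bigcap_{p\in T}E_p$. The Bonferroni inequalities give $|\Psi-\Psi_0|\leq\Psi_1$, where
\[
\Psi_0\coloneqq\Phi\sum_{|T|<K}(-1)^{|T|}1_{E_T},\qquad\Psi_1\coloneqq\sum_{|T|=K}1_{E_T}.
\]
Each of $\Psi_0,\Psi_1$ is a sum of at most $Q^K$ functions that are $1$-bounded with period at most $Q^{K+2}$. Hence \eqref{lattice} holds for both, with error $O(Q^{2K+2}N^{D-1})=O(N^{D-1/2})$. The error for $\Psi$ is thus $O(N^D\M\Psi_1+N^{D-1/2})$, and
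\[
\M\Psi_1\leq\frac1{K!}\Big(\sum_{p<Q}\frac{2^k}p\Big)^K\leq\Big(\frac{C\log L}K\Big)^K\leq e^{-K}.\qedhere
\]
\end{proof}

Put $\kappa\coloneqq P(Q)/\varphi(P(Q))\ll L^{1/10}$. In each application the error in Lemma~\ref{brun} will be multiplied by at most $\kappa^{2^k}$, after which it is still $O(N^D/Q)$.

\subsection{Comparing two Cram\'er models}

For $S\subset\{0,1\}^k$, let $\delta_p(S)$ be the mean value over $(n,h)$ of $\prod_{\omega\in S}\frac p{p-1}1_{p\nmid n+\omega\cdot h}$, and write $\delta_p\coloneqq\delta_p(\{0,1\}^k)$. By pairwise independence and the Bonferroni inequalities,
\begin{equation}\label{local}
\delta_p(S)=\Big(\frac p{p-1}\Big)^{|S|}\Big(1-\frac{|S|}p+O(p^{-2})\Big)=1+O(p^{-2}).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{models}(i)]
Expand $\Delta_h(\Lambda_w-\Lambda_Q)(n)$ according to the set $S$ of those $\omega$ at which $\Lambda_Q$ is chosen. Lemma~\ref{brun} gives
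\[
\|(\Lambda_w-\Lambda_Q)1_{[N]}\|_{\tilde U^k}^{2^k}
=\vol(\Omega_N^k)\Big(\prod_{p<w}\delta_p\Big)\sum_S(-1)^{|S|}\prod_{w\leq p<Q}\delta_p(S)+O(N^{k+1}/Q).
\]
By \eqref{local}, the first product is $O(1)$ and the second is $1+O(1/w)$. Since $\sum_S(-1)^{|S|}=0$, the whole expression is $O(N^{k+1}/w)$.
\end{proof}

\subsection{The Siegel model}

We write the remaining proofs for the case in which the exceptional pair exists. If it does not, then (ii) is trivial, and in (iii) and (iv) one takes $q=1$ and omits the terms containing $\chi$.

\begin{proof}[Proof of Proposition~\ref{models}(ii)]
Let $\Gamma$ be the mean value of $\Delta_h\chi(n)$ over $(n,h)\in\Z^{k+1}$. We claim that $\Gamma\ll q^{-c}$. One could use Weil's bound, as in \cite{tt}, but it is as quick to apply Theorem~\ref{lowering} with $q^2$ in place of $N$. This is allowed, since $q$ is large by \eqref{q-large}.

On $[q^2]$ the character $\chi$ is a Type I sum of length $q$, with $v=1$ and $\lambda=1_{\{1\}}$. A progression in $[q^2]$ whose step is divisible by $q$ has at most $q$ terms. Along any other progression, $q$ consecutive values of $\chi$ sum to zero, because $\chi$ is primitive. Thus $\|\chi\|_{U^{1+}[q^2]}\leq1/q$, and so $\|\chi\|_{U^k[q^2]}\ll q^{-c}$. The claim follows from \eqref{lattice} with $Y=q^2$ and $m=q$.

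For $X\in[N]$, Lemma~\ref{brun} and the Chinese remainder theorem now give
\[
\|\Lambda_Q\chi1_{[X]}\|_{\tilde U^k}^{2^k}
=\vol(\Omega_X^k)\,\Gamma\Big(\frac q{\varphi(q)}\Big)^{2^k}\prod_{\substack{p<Q\\p\nmid q}}\delta_p+O(N^{k+1}/Q)\ll N^{k+1}q^{-c},
\]
where we used \eqref{local} and $q/\varphi(q)\ll\log q$. The function $n^{\beta-1}$ is positive, decreasing and equal to $1$ at $n=1$, so on $[N]$ it is a convex combination of the functions $1_{[X]}$. The triangle inequality and \eqref{q-large} finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{models}(iii)]
On $[N]$ we have $0\leq\Lambda\leq L$ and $0\leq\tilde\Lambda\leq2\kappa\leq L$, which proves the first assertion. Let $\lambda(d)\coloneqq\mu(d)1_{d\mid P(Q)}1_{d\leq\sqrt N}$. By M\"obius inversion,
\[
\tilde\Lambda(n)/\kappa=(\lambda*1)(n)-n^{\beta-1}\big((\lambda\chi)*\chi\big)(n)+E(n),
\]
where $|E(n)|$ is at most twice the number of divisors $d>\sqrt N$ of $(n,P(Q))$. The first two functions on the right are Type I sums of length $Q$, as $\sqrt N\leq N/Q^2$. Rankin's trick with $\eta\coloneqq1/\log Q$ gives
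\[
\sum_{n\leq N}|E(n)|\leq2N\sum_{\substack{d\mid P(Q)\\d>\sqrt N}}\frac1d
\leq2N^{1-\eta/2}\prod_{p<Q}\Big(1+\frac{p^\eta}p\Big)\ll NL\exp(-L^{9/10}/2),
\]
since $p^\eta<3$. So $E$ is $Q$-negligible. The coefficients in the resulting expression for $(\Lambda-\tilde\Lambda)/L$ have total size $(1+3\kappa)/L\leq1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{models}(iv)]
Consider a progression of step $d$ in the class $b$ modulo $d$. If $d\geq Q$, it has $O(N/Q)$ terms and the trivial bound suffices. If $d<Q$ and $(b,d)>1$, then $\tilde\Lambda$ vanishes on it and $\Lambda$ sums to at most $L$. It remains to show that \eqref{pnt} also holds for $\tilde\Lambda$.

Let $\Phi$ be $1_{b+d\Z}$ or $\chi1_{b+d\Z}$. All prime factors of $dq$ are less than $Q$, so $\M(\Lambda_Q\Phi)$ is the average of $\Phi$ over the units modulo $dq$. In the first case this is $1/\varphi(d)$. In the second it is $1_{q\mid d}\,\chi(b)/\varphi(d)$, as one sees by expanding $1_{b+d\Z}$ in characters modulo $d$ and recalling that $\chi$ is primitive. In both cases Lemma~\ref{brun} gives
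\[
\sum_{n\leq x}\Lambda_Q(n)\Phi(n)=x\,\M(\Lambda_Q\Phi)+O(N/Q)\qquad(0\leq x\leq N).
\]
In the second case we insert the monotone weight $n^{\beta-1}$ by partial summation, which replaces $x$ by $x^\beta/\beta+O(1)$. Subtracting the two estimates gives \eqref{pnt} for $\tilde\Lambda$.
\end{proof}

\section{A minor arc estimate}\label{sec:minor}

We turn to Theorem~\ref{lowering}. The next proposition is the key step. Note that it assumes nothing about the functions $g_j$ beyond their size and support.

\begin{proposition}[Dilates do not share a minor arc frequency]\label{minor}
Let $1\leq m\leq2^k$, let $g_1,\dots,g_m\colon[N]\to[-1,1]$, and let $t_1,\dots,t_m$ be integers, at least one of which is $0$. Let $A\geq1$ and $R\coloneqq(4A)^{2^m+1}$. Suppose that $\theta\in\R$ satisfies $\|\ell\theta\|\geq R/N$ for every $\ell\in[R]$. Then
\begin{equation}\label{minor-bound}
\frac1{AN}\sum_{a\sim A}\sum_{r\in[a]}\Big|\sum_ne(\theta n)\prod_{j=1}^mg_j\big(a(n+t_j)+r\big)\Big|\ll A^{-1/2^m}.
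\end{equation}
\end{proposition}

\begin{proof}
Call the left-hand side $T$, and remove the absolute values by inserting complex numbers $z_{a,r}$ of modulus $1$. For $a\sim A$, define $W(a,\cdot)$ on $\Z$ by $W(a,an+r)\coloneqq z_{a,r}e(\theta n)$, where $n\in\Z$ and $r\in[a]$. All that we shall use about $W$ is that
\begin{equation}\label{quasi}
|W(a,x)|=1,\qquad W(a,x+a)=e(\theta)W(a,x).
\end{equation}
Let $V\colon\Z^2\to\C$ agree with $W$ when $a\sim A$ and $x\in[N]$, and vanish elsewhere. As some $t_j$ is $0$, we have
\[
T=\frac1{AN}\sum_{a,x}V(a,x)\prod_{j=1}^mg_j(x+at_j).
\]

We first eliminate the $g_j$. Write $\partial_{j,u}V(a,x)\coloneqq V(a,x)\overline{V(a+u,x-ut_j)}$. Substituting $y=x+at_1$ and applying Cauchy--Schwarz in $y$, we get
\begin{align*}
|T|^2&\leq\frac1{A^2N}\sum_{y\in\Z}\Big|\sum_aV(a,y-at_1)\prod_{j=2}^mg_j\big(y+a(t_j-t_1)\big)\Big|^2\\
&=\frac1A\sum_{|u|\leq A}\ \frac1{AN}\sum_{a,x}\partial_{1,u}V(a,x)\prod_{j=2}^m\big(\Delta_{u(t_j-t_1)}g_j\big)(x+at_j).
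\end{align*}
The inner expression has the same form as $T$, with one function fewer: the new functions are $1$-bounded and supported on $[N]$, and the support of $\partial_{1,u}V$ lies in that of $V$. After $m$ such steps, and H\"older's inequality in the variables $u_j$, we arrive at
\begin{equation}\label{after-cs}
|T|^{2^m}\ll\frac1{A^{m+1}N}\sum_{|u_1|,\dots,|u_m|\leq A}\ \sum_{a\sim A}\Big|\sum_x\partial_{m,u_m}\cdots\partial_{1,u_1}V(a,x)\Big|.
\end{equation}
The terms in which some $u_j$ vanishes contribute $O(1/A)$. It therefore suffices to bound the sum over $x$ by $N/A$ when $u_1\cdots u_m\neq0$.

Fix such a tuple $u$, and fix $a$. We may assume that $a_\omega\coloneqq a+\omega\cdot u\sim A$ for every $\omega\in\{0,1\}^m$, since otherwise the sum vanishes. The sum then equals $\sum_{x\in I}\Phi(x)$, where $I\subset[N]$ is an interval and
\[
\Phi(x)\coloneqq\prod_{\omega\in\{0,1\}^m}\mathcal C^{|\omega|}W\Big(a_\omega,\,x-\sum_j\omega_ju_jt_j\Big).
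\]
Let $H\coloneqq\prod_\omega a_\omega$. By \eqref{quasi},
\[
\Phi(x+H)=e(\ell\theta)\Phi(x),\qquad\text{where }\ell\coloneqq\sum_\omega(-1)^{|\omega|}\frac H{a_\omega}\in\Z.
\]
We have $H\leq(2A)^{2^m}\leq R/A$ and $|\ell|\leq2^mH\leq R$. Moreover $\ell\neq0$. Indeed, $a+y\cdot u$ is positive at the vertices of $[0,1]^m$ and hence on the whole cube, and the fundamental theorem of calculus gives
\[
\sum_\omega\frac{(-1)^{|\omega|}}{a+\omega\cdot u}=m!\,u_1\cdots u_m\int_{[0,1]^m}\frac{dy}{(a+y\cdot u)^{m+1}}\neq0.
\]
So $\|\ell\theta\|\geq R/N$. Summing a geometric series in each residue class modulo $H$, we conclude that
\[
\Big|\sum_{x\in I}\Phi(x)\Big|\leq\frac H{\|\ell\theta\|}\leq\frac{HN}R\leq\frac NA.\qedhere
\]
\end{proof}

\section{Orthogonality to dual functions}\label{sec:dual}

Throughout this section $1\leq s<k$, the function $g\colon[N]\to[-1,1]$ is arbitrary, and
\[
F\coloneqq\D_{s+1}g.
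\]
Put $\eps_1\coloneqq\|g\|_{U^{1+}[N]}$ and $\eps_j\coloneqq\|g\|_{U^j[N]}$ for $j\geq2$. Let $\eps$ be any number with
\[
\max(\eps_s,1/N)\leq\eps\leq1.
\]
We shall show that if $\eps$ is small, then $F$ is nearly orthogonal to each of the functions in Definition~\ref{admissible}.

\subsection{Type II sums}

\begin{proposition}[Type II estimate]\label{type2}
Let $1\leq A\leq N$ and $0<X\leq N$, and let $\gamma$ be a complex sequence with $|\gamma|\leq\tau^2$. Then
\[
\sum_{a\sim A}\Big|\sum_{1\leq b\leq X/a}\gamma(b)F(ab)\Big|\ll NL^C(A^{-c}+A^C\eps).
\]
\end{proposition}

\begin{proof}
Let $B\coloneqq N/A$, so that only $b\in[B]$ occur. We have $1_{[X/a]}(b)=\int_0^1\widehat{1_{[X/a]}}(\xi)e(-\xi b)\,d\xi$. Here $|\widehat{1_{[X/a]}}(\xi)|\leq\min(N,\|\xi\|^{-1})$, and this majorant is independent of $a$ and has integral $O(L)$. We absorb $e(-\xi b)$ into $\gamma$ and divide $\gamma$ by a power of $L$. It then suffices to prove that
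\begin{equation}\label{sigma}
\Sigma\coloneqq\frac1N\sum_{a\sim A}\Big|\sum_b\gamma(b)F(ab)\Big|\ll A^{-c}+A^C\eps
\end{equation}
whenever $\gamma$ is supported on $[B]$ and $\sum_b|\gamma(b)|^{2^s}\leq B$. For such $\gamma$ and any $h\in\Z^{s-1}$, H\"older's inequality gives $\sum_b|\Delta_h\gamma(b)|^2\leq B$, and hence
\begin{equation}\label{gamma-bounds}
\int_0^1\big|\widehat{\Delta_h\gamma}(\theta)\big|^2\,d\theta\leq B,\qquad
\sup_\theta\big|\widehat{\Delta_h\gamma}(\theta)\big|^2\leq B^2.
\end{equation}
Also, $\Delta_h\gamma$ vanishes identically for all but $O(B^{s-1})$ values of $h$.

Insert \eqref{dual-rec} into $\Sigma$, and apply Lemma~\ref{dilate} to each $\D_s(\Delta_tg)$. This gives
\[
\Sigma\ll\frac1{AN}\sum_{a\sim A}\sum_{|t|<N}\|\gamma\,g_{a,t}\|_{s,B}.
\]
By H\"older's inequality and \eqref{recursion}, and writing $t=ay+r$, we obtain
\[
\Sigma^{2^s}\ll\frac1{ANB^{s+1}}\sum_{a\sim A}\sum_{r\in[a]}\sum_{h\in\Z^{s-1}}\sum_{y\in\Z}\Big|\sum_b\Delta_h\gamma(b)\,\Delta_hg_{a,r}(b+y)\Big|^2.
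\]
Parseval's identity in $y$ turns this into
\begin{equation}\label{parseval}
\Sigma^{2^s}\ll\frac1{N^2B^s}\sum_{h\in\Z^{s-1}}\int_0^1\big|\widehat{\Delta_h\gamma}(-\theta)\big|^2G_h(\theta)\,d\theta,
\end{equation}
where
\[
G_h(\theta)\coloneqq\sum_{a\sim A}\sum_{r\in[a]}\big|\widehat{\Delta_hg_{a,r}}(\theta)\big|^2.
\]
Let $m\coloneqq2^{s-1}$ and $R\coloneqq(4A)^{2^m+1}$. Let $\mathfrak M$ be the set of $\theta\in[0,1]$ such that $\|\ell\theta\|<R/N$ for some $\ell\in[R]$. Its measure is at most $2R^2/N$.

\emph{Minor arcs.} Let $\theta\notin\mathfrak M$. For each fixed $h$ we apply Proposition~\ref{minor}, with every $g_j$ equal to $g$ and with the numbers $\omega\cdot h$, $\omega\in\{0,1\}^{s-1}$, as the $t_j$. Together with the trivial bound $\widehat{\Delta_hg_{a,r}}(\theta)\ll B$, it gives
\[
G_h(\theta)\ll B\cdot A^{1-c}N=A^{-c}N^2.
\]
By the first bound in \eqref{gamma-bounds}, these $\theta$ contribute $O(A^{-c})$ to \eqref{parseval}.

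\emph{Major arcs.} For $\theta\in\mathfrak M$ and all $a,r$, we claim that
\begin{equation}\label{major}
\sum_{h\in\Z^{s-1}}\big|\widehat{\Delta_hg_{a,r}}(\theta)\big|^2\ll R^4\eps^{2^s}N^{s+1}.
\end{equation}
For $s\geq2$ this follows from Lemma~\ref{fixed}. For $s=1$, choose $\ell\in[R]$ with $\|\ell\theta\|<R/N$, and split the sum $\sum_ng(an+r)e(\theta n)$ into residue classes modulo $\ell$. In each class, over the range where $an+r\in[N]$, the factor $e(\theta n)$ has total variation $O(R)$, and the partial sums of $g(an+r)$ have size at most $\eps N$. Partial summation gives $\widehat{g_{a,r}}(\theta)\ll R^2\eps N$, which is \eqref{major}.

There are $O(A^2)$ pairs $(a,r)$. By \eqref{major} and the second bound in \eqref{gamma-bounds}, the contribution of $\mathfrak M$ to \eqref{parseval} is
\[
\ll\frac1{N^2B^s}\cdot\frac{R^2}N\cdot B^2\cdot A^2R^4\eps^{2^s}N^{s+1}=A^sR^6\eps^{2^s}.
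\]
Thus $\Sigma^{2^s}\ll A^{-c}+A^C\eps^{2^s}$, and \eqref{sigma} follows.
\end{proof}

\subsection{Type I sums}

\begin{proposition}[Type I estimate]\label{type1}
If $f$ is a Type I sum of length $M$, then
\[
\sum_{n\leq N}f(n)F(n)\ll NL^C(\eps+M^{-1})^c.
\]
\end{proposition}

\begin{proof}
Write $f=v\cdot(\lambda*\chi)$ as in Definition~\ref{admissible}. We may assume that $q\leq N$, since otherwise $\lambda=0$. Put $\gamma\coloneqq\lambda*\chi$, so that $|\gamma|\leq\tau^2$. By partial summation it is enough to bound $\sum_{n\leq X}\gamma(n)F(n)$ for $X\in[N]$.

Let $A\coloneqq(\eps+M^{-1})^{-\eta}$, where $\eta>0$ is small in terms of $k$. If $A\leq L^2$, the trivial bound $O(NL^3)$ suffices, so suppose that $A>L^2$. Let $\mathcal P$ be the set of all primes $p\sim A$ not dividing $q$. There are $\gg A/\log A$ primes $p\sim A$, and at most $L/\log A$ of them divide $q$. Hence
\[
\sigma\coloneqq\sum_{p\in\mathcal P}\frac1p\gg\frac1L.
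\]
With $\rho$ as in Lemma~\ref{tk}, complete multiplicativity gives $\chi\rho=(\chi1_{\mathcal P})*\chi-\sigma\chi$. Convolving with $\lambda$, we find that
\[
\sigma\sum_{n\leq X}\gamma(n)F(n)
=\sum_{p\in\mathcal P}\chi(p)\sum_{b\leq X/p}\gamma(b)F(pb)-\sum_d\lambda(d)\sum_{b\leq X/d}\chi(b)\rho(b)F(db).
\]
The first term is $O(NL^C(A^{-c}+A^C\eps))$ by Proposition~\ref{type2}. In the second we have $N/d\geq qM$, so Lemmas~\ref{dilate} and~\ref{tk} bound it by
\[
\ll\sum_{d\leq N/(qM)}\tau(d)\frac Nd\,\|\chi\rho1_{[X/d]}\|_{s+1,N/d}\ll NL^2\Big(\frac1A+\frac{A^C}M\Big)^c.
\]
The exponents in these two bounds do not depend on $\eta$. If $\eta$ is small enough, both terms are therefore $O(NL^CA^{-c})$, as required.
\end{proof}

\subsection{Lowering the degree}

\begin{proposition}[M\"obius and von Mangoldt against dual functions]\label{vaughan}
If $f$ is $\mu$ or $\Lambda$, then
\[
\sum_{n\leq N}f(n)F(n)\ll NL^C\eps^c.
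\]
\end{proposition}

\begin{proof}
Let $U\coloneqq\eps^{-\eta}$ and $V\coloneqq N/U^2$, where $0<\eta\leq1/2$ is small in terms of $k$. Note that $1\leq U\leq N/U$. Denoting truncations by subscripts, we have Vaughan's identity \cite{vaughan}
\[
f=f_{\leq V}+\mu_{\leq U}*(1*f)-(\mu_{\leq U}*f_{\leq V})*1+(\mu_{>U}*1)*f_{>V},
\]
which follows from $f_{>V}=(\mu_{\leq U}+\mu_{>U})*1*f_{>V}$. We sum each term against $F$ over $[N]$.

The first term contributes $O(NL/U^2)$. If $f=\mu$, the second term is $\mu_{\leq U}$ and contributes $O(N/U)$. If $f=\Lambda$, the second term is
\[
\mu_{\leq U}*\log=\log\cdot(\mu_{\leq U}*1)-(\mu_{\leq U}\log)*1,
\]
which is $L$ times a difference of two Type I sums of length $U$, with $q=1$. The third term is also $L$ times a Type I sum of length $U$, because $UV=N/U$. By Proposition~\ref{type1}, these Type I terms contribute $O(NL^CU^{-c})$.

The last term contributes at most
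\[
\sum_{U<a\leq U^2}\tau(a)\Big|\sum_{b\leq N/a}f_{>V}(b)F(ab)\Big|.
\]
Cover the range of $a$ by $O(L)$ ranges $a\sim A$ with $U\leq A\leq U^2$, and apply Proposition~\ref{type2} with $\gamma=f_{>V}1_{[N]}/L$. The factor $\tau(a)$ is absorbed by the saving $A^{-c}$, so the total is $O(NL^C(U^{-c}+U^C\eps))$. For small enough $\eta$ this is $O(NL^C\eps^c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lowering}]
Suppose now that $g$ is $M$-admissible, and take $\eps\coloneqq\max(\eps_s,1/M)$. In the sum $\sum_ng(n)F(n)$, expand the factor $g(n)$ as in Definition~\ref{admissible}(iii). We treat $\mu$ and $\Lambda$ by Proposition~\ref{vaughan}, the Type I sums by Proposition~\ref{type1}, and the negligible functions by the bound $|F|\leq1$. In view of \eqref{duality}, this gives
\[
\eps_{s+1}^{2^{s+1}}\ll\frac1N\sum_ng(n)F(n)\ll L^C(\eps_s+M^{-1})^c.
\]
Applying this for $s=1,\dots,k-1$ yields $\eps_k\ll L^C(\eps_1+M^{-1})^c$.
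\end{proof}

\section{Finishing the proof of the main theorem}\label{sec:mobius}

Theorem~\ref{lowering} and Proposition~\ref{models} are now proved, and with them \eqref{siegel-bound} and \eqref{main-lambda}. We obtain \eqref{main-mu} by imitating the classical deduction of $\sum_{n\leq N}\mu(n)=o(N)$ from the prime number theorem.

\begin{proof}[Proof of \eqref{main-mu}]
Let $F\coloneqq\D_k(\mu1_{[N]})$ and $w\coloneqq\sqrt L$. Since $\mu\log=-\mu*\Lambda$ and $\sum_{n\leq N}\log(N/n)\ll N$, we have
\[
L\sum_{n\leq N}\mu(n)F(n)=-\sum_{n\leq N}(\mu*\Lambda)(n)F(n)+O(N).
\]
By M\"obius inversion,
\[
(\mu*\Lambda_w)(n)=\frac{P(w)}{\varphi(P(w))}\mu(n)1_{n\mid P(w)},
\]
and so $\sum_n|(\mu*\Lambda_w)(n)|\ll2^w\log w\ll N$. We may thus replace $\Lambda$ by $\Lambda-\Lambda_w$ above. By \eqref{duality},
\begin{equation}\label{mu-final}
NL\|\mu\|_{U^k[N]}^{2^k}\ll N+\sum_{d\leq N}\Big|\sum_{b\leq N/d}(\Lambda-\Lambda_w)(b)F(db)\Big|.
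\end{equation}
Write $Y\coloneqq N/d$. If $Y\geq e^{\sqrt L}$, then $Y$ is large and $w\leq\exp((\log Y)^{1/10})$, so \eqref{main-lambda} applies with $Y$ in place of $N$. By Lemma~\ref{dilate}, the inner sum is then
\[
\ll Y\|\Lambda-\Lambda_w\|_{U^k[Y]}\ll YL^{-c}.
\]
These $d$ contribute $O(NL^{1-c})$ to \eqref{mu-final}. For the remaining $d$ the inner sum is $O(Y\log w)$, by the estimates of Chebyshev and Mertens, and their reciprocals sum to $O(\sqrt L)$. They therefore contribute $O(N\sqrt L\log L)$. Hence $\|\mu\|_{U^k[N]}^{2^k}\ll L^{-c}$, which completes the proof of Theorem~\ref{main}.
\end{proof}

\end{document}
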